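# Choiceless Computation with Permutation Groups Captures Quasi-Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Choiceless Polynomial Time by letting programs hold cosets of permutation groups as values. A program cannot list the members of a coset. It handles cosets through a fixed set of elementary polynomial-time operators. The resulting logic, CPT+grp, has polynomial-time model-checking and contains Dahan's group order logic FP+ord. We prove that the same programs, given quasi-polynomial resources, canonize all finite structures. They therefore capture quasi-polynomial time without an order and without any form of choice. With polynomial resources they capture P on every class that excludes a topological subgraph, and in particular on graphs of bounded degree. The main step removes the arbitrary choice that Babai's algorithm makes when it finds a large alternating group of automorphisms.

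## I. Introduction

Chandra and Harel [10] and Gurevich [18] asked whether some logic expresses exactly the polynomial-time properties of finite structures. An algorithm may pick elements arbitrarily, whereas a logic must respect the symmetries of its input. The question is whether anything is lost under this restriction.

For the best-known candidates, something is lost. Fixed-point logic with counting does not capture P [8], and neither does rank logic [21]. A recent preprint [28] proves the same for Choiceless Polynomial Time with counting (CPT) [7]. Positive results concern restricted classes, such as those with an excluded minor [15] or with Abelian colors [1].

Group-theoretic algorithms go much further. Graphs of bounded degree can be canonized in polynomial time [5], [23], and isomorphism is in P for graphs that exclude a topological subgraph [16]. Babai gave quasi-polynomial algorithms for isomorphism and canonization of all graphs [2], [3]. The bound for isomorphism was recently improved to $n^{O(\log n)}$ [19].

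Dahan [11] set out to bring these methods into logic. His logic FP+ord computes the order of a group with a definable generating set, and it simulates the Babai–Luks algorithm on structures with Abelian colors. He later found an obstacle to going further: the subgroups that such algorithms construct may have no small invariant generating set [12]. That paper also notes that no candidate logic was known to canonize even graphs with bounded color classes.

We avoid this obstacle by hiding the generators. A coset becomes a single value, as in the algorithmic framework of Schweitzer and Wiebking [29]. The evaluator may store it in any way, because a program sees it only through invariant operations. Each operation reduces to the Schreier–Sims algorithm. We write CPT+grp for the programs with polynomial resource bounds, and CQT+grp for those with bounds $2^{(\log n)^{O(1)}}$.

**Theorem 1.** *For every signature, CQT+grp canonizes all finite structures. Hence it captures quasi-polynomial time.*

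**Theorem 2.** *For every $h$, CPT+grp canonizes the structures whose Gaifman graph excludes $K_h$ as a topological subgraph. It also canonizes the structures with ordered color classes of size at most $h$. Hence it captures P on these classes.*

One can obtain an artificial logic for quasi-polynomial time by running Turing machines on Babai's canonical form. Theorem 1 says that the operations of one candidate logic for P already suffice. With them, choice can be removed from every isomorphism-invariant polynomial-time algorithm at quasi-polynomial cost. We know of no earlier candidate for which this has been proved. We do not settle whether CPT+grp captures P.

Babai's algorithm cannot simply be transcribed. When it finds that the automorphisms induce the alternating group on a large set $C$, it orders $C$ arbitrarily and processes the rest of the input along that order. A choiceless program cannot do this, since an invariant set of orderings has at least $|C|!/2$ members. A typical instance is a Cai–Fürer–Immerman graph over an unordered complete graph, but arbitrary groups can take the place of $\mathbb Z_2$. One could add a symmetric choice operator in the spirit of [22]. We show that this is unnecessary.

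Our solution has two parts. We first shrink the ambient group until it agrees with the automorphisms about which points of $C$ each element depends on. We then fix polylogarithmically many points of $C$, and use commutators to split the remaining problem into independent local problems. These are solved in parallel and glued. This use of spare points resembles Nagpal's shift theorem for FI-modules [26].

Section II defines the logic and Section III develops its basic properties. Section IV proves Theorem 2 by expressing methods of Babai and Luks [5], Miller [25], and Grohe, Neuen and Wiebking [17]. Section V proves Theorem 1. Its first subsection follows Babai, and the other two contain the new argument.

## II. The Coset Operators

### A. Preliminaries

Structures are finite and relational. A logic *canonizes* a class if it defines, on each member, an isomorphic copy whose domain consists of numbers. It *captures* a time class on a class of structures if every invariant property in the time class agrees there with some sentence, and sentences translate effectively into machines with such time bounds.

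Maps are composed from left to right, and logarithms are binary. A *string* on $D$ is a map $x:D\to\mathbb N$. Its image under a bijection $\lambda$ is given by $x^\lambda(a^\lambda)=x(a)$. We regard subsets and relations as strings.

If $G$ acts on $X$, then $G^X$ is the induced permutation group and $G_w$ is the stabilizer of $w$. We call $G$ *giant on $X$* if $G^X\ge\mathrm{Alt}(X)$. A *section* is a quotient of a subgroup. We write $\mathrm{alt}(G)$ for the largest $m\ge5$ such that $\mathrm{Alt}(m)$ is a section of $G$, and put $\mathrm{alt}(G)=4$ if there is none. The class $\Gamma_d$ consists of the groups whose composition factors embed in $\mathrm{Sym}(d)$. It contains $\mathrm{Sym}(d)$ and is closed under sections and extensions [23].

We use the following published facts. Some depend on the classification of finite simple groups.

- **(F1)** [4] For each $d$ there is a $c$ such that every primitive group in $\Gamma_d$ of degree $b$ has order at most $b^c$.
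- **(F2)** [9], [24] A primitive group of degree $b$ has order at most $b^{1+\log b}$, or is one of four Mathieu groups, or lies between $\mathrm{Alt}(m)^r$ and $\mathrm{Sym}(m)\wr\mathrm{Sym}(r)$. In the last case it acts on the $r$-tuples of $e$-subsets of an $m$-set, where $1\le e\le m/2$.
- **(F3)** [13, Theorem 5.2B] Let $|C|\ge10$ and $r\le|C|/4$. If $H\le\mathrm{Sym}(C)$ has index less than $\binom{|C|}{r}$, there is a unique set $S$ with $|S|<r$ and
$$\mathrm{Alt}(C\setminus S)\le H\le\mathrm{Sym}(S)\times\mathrm{Sym}(C\setminus S).$$
- **(F4)** [2] Let $L\le\mathrm{Sym}(X)$ be giant on an invariant set $T$ with $|T|>\max(8,2+\log|X|)$. Call $w\in X$ *affected* if $L_w$ is not giant on $T$. The pointwise stabilizer of all unaffected points is giant on $T$. Within an affected $L$-orbit $O$, the pointwise stabilizer of $T$ has orbits of size at most $|O|/|T|$.
- **(F5)** [9] Every 6-transitive finite permutation group is giant.

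We also use the standard polynomial-time algorithms for permutation groups on ordered sets [6], [20], [30]. They provide orders, membership tests, pointwise stabilizers, blocks, kernels and preimages under actions, chief series, and the natural actions of alternating composition factors.

### B. Cosets as values

A *coset from $D$ to $E$* is a non-empty set $\Lambda$ of bijections $D\to E$ with $\Lambda\Lambda^{-1}\Lambda\subseteq\Lambda$. Its *left group* is $\Lambda\Lambda^{-1}\le\mathrm{Sym}(D)$ and its *right group* is $\Lambda^{-1}\Lambda\le\mathrm{Sym}(E)$. Permutation groups are special cases. The *hull* of a non-empty set of bijections $D\to E$ is the least coset containing it. We put
$$\Lambda[a\to b]=\{\lambda\in\Lambda: a^\lambda=b\}.$$

CPT computes with hereditarily finite sets over the input domain $A$; see [7], [14]. Its terms are built from the empty set, the set of atoms, pairing, union, extraction from a singleton, cardinality, and comprehension. Conditions are Boolean combinations of equalities and input relations. Numbers are von Neumann ordinals.

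**Definition II.1.** The *objects* over $A$ are the elements of $A$, the finite sets of objects, and the cosets between finite sets of objects. The set operations treat a coset as an atom. The *size* of an object is the number of its hereditary constituents, where the constituents of a coset from $D$ to $E$ are just $D$ and $E$.

**Definition II.2.** The *coset operators* are the following. Each returns $\emptyset$ if its arguments do not meet the stated conditions.

1. $\mathsf{dom}(\Lambda)$, $\mathsf{cod}(\Lambda)$ and $\mathsf{ord}(\Lambda)$ return $D$, $E$, and $|\Lambda|$ in binary.
2. $\mathsf{join}(X)$ takes a non-empty set $X$ of cosets and explicit bijections from $D$ to $E$. It returns the least coset containing them all.
3. $\mathsf{div}(\Lambda,\Lambda')$ is the hull of $\Lambda^{-1}\Lambda'$, for two cosets with the same domain.
4. $\mathsf{fix}(\Lambda,a,b)$ is $\Lambda[a\to b]$.
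5. $\mathsf{res}(\Lambda,D')$ is the set $\Lambda|D'$ of restrictions, provided that all members map $D'$ onto the same set.
6. $\mathsf{ext}(\Lambda,H)$ takes a subgroup $H$ of the right group $P$. It extends each $\lambda\in\Lambda$ to the set $\Lambda/H=\{\alpha H:\alpha\in\Lambda\}$ by sending $\alpha H$ to $\lambda^{-1}\alpha H\in P/H$.
7. $\mathsf{lift}(\Lambda,f,g)$ takes maps $f:D'\to\mathbb N^D$ and $g:E'\to\mathbb N^E$, where $D'\cap D=E'\cap E=\emptyset$. It returns all $\lambda\sqcup\beta$ such that $\lambda\in\Lambda$, $\beta:D'\to E'$ is a bijection, and $g(a^\beta)=f(a)^\lambda$ for all $a\in D'$. The condition is that every $\lambda\in\Lambda$ admits such a $\beta$.
8. $\mathsf{glue}(\Lambda,(\Lambda_{a,b}))$ takes a family of cosets. Here $a$ ranges over a set $I\subseteq D$ with constant image under $\Lambda$, and $b$ ranges over the possible images of $a$. The coset $\Lambda_{a,b}$ goes from $D\sqcup D_a$ to $E\sqcup E_b$. The sets $D_a$ are pairwise disjoint, and so are the sets $E_b$. The conditions are
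$$\Lambda[a\to b]\subseteq\Lambda_{a,b}|D,\qquad \Lambda_{a,b}\Lambda_{a',b}^{-1}\Lambda_{a',b'}\subseteq\Lambda_{a,b'},$$
where all members of $\Lambda_{a,b}$ must map $D$ onto $E$. The result consists of the bijections $\theta$ on $D\sqcup\bigsqcup_aD_a$ with $\theta|D\in\Lambda$ and $\theta|(D\sqcup D_a)\in\Lambda_{a,a^\theta}$ for all $a\in I$.

The operator $\mathsf{lift}$ gives induced actions on tuples and subsets, as well as wreath products with symmetric groups. Applied to a one-point coset, it gives all color-preserving bijections between two colored sets. The operator $\mathsf{glue}$ combines independent extensions of a common base. Its second condition ensures that the result is a coset.

**Definition II.3.** A *program* consists of two terms $t_{\rm step}(z)$ and $t_{\rm out}(z)$, which may use the coset operators, and a bound $p$. Starting from $\emptyset$, it iterates $t_{\rm step}$ until the value is stable and then applies $t_{\rm out}$. The output is $\emptyset$ if this takes more than $p(|A|)$ iterations, or if any subterm takes a value of size greater than $p(|A|)$. The program accepts when its output is non-empty.

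In CPT+grp the bound is a polynomial. In CQT+grp it has the form $c\cdot2^{(\log n)^c}$.

## III. First Properties of CPT+grp

### A. Model-checking

**Lemma III.1.** *Every program is isomorphism-invariant and can be evaluated in time polynomial in $|A|+p(|A|)$, with a polynomial computable from the program. The logic CPT+grp contains CPT and FP+ord.*

*Proof.* All operations and the size measure commute with renaming of atoms, which gives invariance.

The evaluator numbers objects as it creates them. It stores a coset as $\alpha H$, with one member $\alpha$ and a reduced generating set of the right group $H$. Equality and inclusion of cosets are decided by membership tests.

The hull of the cosets $\alpha_iH_i$ is $\alpha_1\langle H_i,\alpha_1^{-1}\alpha_i:i\rangle$. The hull of $H\delta H'$ is $\delta\langle\delta^{-1}H\delta,H'\rangle$. These formulas evaluate $\mathsf{join}$ and $\mathsf{div}$. The operators $\mathsf{ord}$, $\mathsf{fix}$ and $\mathsf{res}$ are standard. For $\mathsf{ext}$, we first compute the index, and enumerate the cosets only if it is within the bound.

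The condition of $\mathsf{lift}$ says that every member maps the multiset of values of $f$ to that of $g$. It suffices to test $\alpha$ and the members $\alpha h$ for generators $h$ of $H$. The result is the hull of one extension of each $\alpha h$ together with all extensions of $\alpha$. The latter form a coset of a product of symmetric groups.

The same description applies to $\mathsf{glue}$, with pointwise stabilizers of $E$ in place of symmetric groups. Its conditions can be tested because a set lies in a coset exactly when its hull does.

Finally, CPT contains fixed-point logic with counting. The order of the group generated by a definable set $X$ of permutations is $\mathsf{ord}(\mathsf{join}(X\cup\{\mathrm{id}\}))$. ∎

Programs simulate Turing machines on ordered data with polynomial overhead. Canonization therefore implies capture in Theorems 1 and 2.

We describe programs as recursive procedures, in which a call may launch a set of calls in parallel and wait for their results. To simulate such a procedure, a program keeps the set of all calls launched so far, with their local variables. One iteration advances every call that is not waiting. The cost is polynomial in the total number of steps and objects.

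### B. Labeling cosets

A *labeling coset* of $D$ is a coset $\Lambda$ from $D$ to a set of numbers. Unless stated otherwise, $G$ denotes its left group and $\hat G$ its right group.

**Lemma III.2.** *A program can perform the following tasks at a cost polynomial in the size of their input and output.*

- *(a) Compute an ordered list of generators of $\hat G$, and form the hull of the product of $\Lambda$ with a given bijection or group on its codomain.*
- *(b) Compute the common image under $\Lambda$ of a $G$-invariant string or relation of fixed arity, and the common preimage of a $\hat G$-invariant one.*
- *(c) Given an action of $\hat G$ on a set of numbers, construct the corresponding $G$-set $Y$ and extend $\Lambda$ to $D\sqcup Y$.*
- *(d) For any cosets $\Lambda$ and $\Delta\subseteq\Lambda|D'$, construct the* preimage *$\{\lambda\in\Lambda:\lambda|D'\in\Delta\}$.*

*Proof.* (a) We have $\hat G=\mathsf{div}(\Lambda,\Lambda)$. On ordered sets, repeated use of $\mathsf{fix}$ finds the lexicographically least member of a coset. Doing this along the point stabilizer chain gives generators. Inverses and hulls of products are obtained with $\mathsf{div}$.

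(b) Repeated use of $\mathsf{fix}$ tests whether some member maps a given tuple to a given tuple of labels.

(c) For each orbit, apply $\mathsf{ext}$ to the stabilizer of its least point. Then rename the new codomain points as numbers.

(d) Add a common fixed point $a$ to both cosets with $\mathsf{lift}$. Apply $\mathsf{glue}$ with base $\Delta$ and $I=\{a\}$, and remove $a$ again. ∎

Thus a program can run any group algorithm on $\hat G$ and transport the resulting blocks and actions to $G$. We do this without further comment.

Our procedures use the points of a domain only through equality, the given relations, and the coset operators. They therefore commute with all bijections between domains, and satisfy the following principle.

> **(E)** A group of permutations of the domain that preserves the arguments of a procedure also preserves its result.

To *canonize $x$ in $\Lambda$* is to construct, by such a procedure, a coset $\Lambda'\subseteq\Lambda$ on which $x^\lambda$ is constant. If the stabilizer $G_x$ preserves all the arguments, then by (E) it is the left group of $\Lambda'$. In that case $\Lambda'$ contains every member of $\Lambda$ that gives this image.

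To *branch* over a non-empty set of subcosets of $\Lambda$, we canonize $x$ in each and join the results with the lexicographically least image. This canonizes $x$ in $\Lambda$. Branching over a subgroup $\hat H\le\hat G$ means branching over $\Lambda/\hat H$.

We use $\mathsf{glue}$ in the following form.

**Lemma III.3.** *Let $\Lambda$ be a labeling coset of $D_0\sqcup\bigsqcup_{a\in I}D_a$, where $I\subseteq D_0$. Suppose that $G$ stabilizes $D_0$, has $I$ as an orbit, and permutes the sets $D_a$ accordingly. Let $b_0$ be the least label of $I$, and let $t_b$ be the least element of $\hat G$ mapping $b_0$ to $b$.*

*For each $a\in I$, let $\Theta_a$ be a coset with the same domain and codomain as $\Lambda[a\to b_0]|(D_0\sqcup D_a)$, and with the same restriction to $D_0$. Suppose that all $\Theta_a$ have the same right group. Then a program can construct*
$$\Theta=\{\theta:\ \theta|D_0\in\Lambda|D_0,\quad \theta|(D_0\sqcup D_a)\in\Theta_a\,t_{a^\theta}\text{ for all }a\in I\},$$
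*and this set is a coset. If relations $z_a$ have one common image under all members of the respective $\Theta_a$, then $\bigcup_az_a$ has constant image under $\Theta$.*

*Proof.* Put $\Lambda_{a,b}=\Theta_at_b$. Its restriction to $D_0$ is $\Lambda[a\to b]|D_0$. Since the right groups agree,
$$\Lambda_{a,b}\Lambda_{a',b}^{-1}\Lambda_{a',b'}=\Theta_a(\Theta_{a'}^{-1}\Theta_{a'})t_{b'}=\Lambda_{a,b'}.$$
So $\mathsf{glue}$ applies. If $\hat z$ is the common image, then the image of $\bigcup_a z_a$ is $\bigcup_b\hat z^{\,t_b}$. ∎

## IV. Canonizing Sparse Structures

The first lemma expresses the algorithms of Babai and Luks [5] and Miller [25].

**Lemma IV.1.** *Fix $d$. If $G\in\Gamma_d$, a program can canonize a string or a set of strings in $\Lambda$, and compute its image, at polynomial cost.*

*Proof.* We canonize the restriction of a string $x$ to an invariant set $W$ by recursion. If $|W|\le1$, there is nothing to do.

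If $G$ is intransitive on $W$, let $W_1$ be the orbit that receives the least label and let $W_2=W\setminus W_1$. Treat $W_1$, and then treat $W_2$ in the resulting coset.

If $G$ is transitive on $W$, compute a primitive action on $b\ge2$ blocks and branch over its kernel. By (F1) there are at most $b^c$ branches. In each of them, the orbits on $W$ have size at most $|W|/b$. By induction the recursion has at most $|W|^{c+1}$ leaves.

For a set $X$ of strings, use the same recursion on the set $X|W$ of restrictions, with one more step in the intransitive case. After both calls, $X|W_1$ and $X|W_2$ have known constant images. Use $\mathsf{lift}$ to extend the coset to $(X|W_1)\times(X|W_2)$. The set $X|W$ is a subset of this product, so we canonize it as a single string on at most $|X|^2$ points and restrict back. ∎

The next lemma is Luks's construction by layers [23]. Its cost does not depend on $d$, which matters in Section V.

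**Lemma IV.2.** *Consider a directed graph on $V$ with out-degree at most $d$, in which every vertex is reachable from a given root. A program can construct a labeling coset of $V$ whose group is in $\Gamma_d$. It needs $|V|^{O(1)}$ steps and at most $2|V|$ string canonizations, each on at most $|V|^4$ points under a group in $\Gamma_d$.*

*Proof.* Maintain such a coset on a set $U$, initially the root alone. Canonize the string that counts, for each $u\in U$, its arcs leaving $U$. Lift the coset to these arcs, along the map from an arc to its tail. The kernel of this extension is a product of symmetric groups of degree at most $d$.

Next canonize the relation of having the same head. Lift to the heads, each represented by its set of arcs. Restrict to $U$ and the heads, and repeat. ∎

For Theorem 2 we need one structural result. Given a graph and a set $X$ of vertices, start from the partition in which each vertex of $X$ is a singleton and the remaining vertices form one part. Alternately apply color refinement and split every part of size at most $t$ into singletons, until neither changes the partition. Let $\mathrm{cl}_t(X)$ be the union of the final singletons.

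- **(F6)** [17, Theorem 4.1]; see also [27]. If the graph excludes $K_h$ as a topological subgraph and $t\ge3h^3$, then every component left after deleting $\mathrm{cl}_t(X)$ has fewer than $h$ neighbors.

*Proof of Theorem 2.* For ordered color classes of size at most $h$, the color-preserving labelings form a coset with group in $\Gamma_h$. Lift it to tuples and apply Lemma IV.1.

Now suppose that the Gaifman graph excludes $K_h$ as a topological subgraph, and put $t=3h^3$.

We first show that, for an ordered set $X$ in any graph, a program can construct a labeling coset of $\mathrm{cl}_t(X)$ with group in $\Gamma_t$. Maintain such a coset on the set of parts of the current partition. Initially the parts are ordered.

In a round of color refinement, each new part is identified by a string on the old parts. This string records the old part containing it and its neighbor counts. Canonize this set of strings, lift to the new parts, and restrict to them. In a splitting round, canonize the string of part sizes and lift along containment. Each fiber has at most $t$ elements, so the group stays in $\Gamma_t$. At the end, canonize the sizes and restrict to the singletons.

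A *piece* is a pair $(\bar u,Z)$ in which $Z$ is a non-empty connected set, $\bar u$ enumerates its neighborhood without repetition, and $|\bar u|<h$. The set $Z$ is a component of the graph without $\bar u$, so there are polynomially many pieces. By induction on $|Z|$, we compute for every piece a numerical copy of the structure induced on $\bar u\cup Z$, with $\bar u$ numbered first.

For each $v\in Z$, let $D=\mathrm{cl}_t(\bar uv)$ in the graph induced on $\bar u\cup Z$, and construct its labeling coset. By (F6), every component $Z'$ of $Z\setminus D$ has fewer than $h$ neighbors. These neighbors lie in $D$, and $|Z'|<|Z|$.

Form a string on the tuples $\bar w$ over $D$ of length at most $h$ or the maximum arity, whichever is larger. It records the relations satisfied by $\bar w$ and its equalities with entries of $\bar u$. It also records the multiset of copies of those pieces $(\bar w,Z')$ for which $Z'$ is such a component. These values are ordered data, so we can represent them by their ranks.

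Canonize this string by Lemma IV.1. Its image describes a numerical copy of the structure on $D$. Attach the recorded copies along each increasing tuple of labels. Every tuple of a relation is a clique, so it lies within $D$ or within one attached piece. The result is therefore a copy of the structure on $\bar u\cup Z$. Renumber it to put $\bar u$ first, and take the least copy over all $v$.

Finally, the components of the Gaifman graph are pieces with empty $\bar u$. Sort their copies and take the disjoint union. ∎

## V. Canonizing All Structures

**Theorem V.1.** *A program can canonize any string on $D$ in any labeling coset of $D$, at cost $2^{(\log|D|)^{O(1)}}$.*

Theorem 1 follows by starting from the coset of all labelings of $A$, lifting it to tuples, and canonizing the relations.

Throughout this section, $n$ is the maximum of $|D|^4$ and a sufficiently large absolute constant, where $D$ is the original domain. Put
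$$\ell=\lceil\log n\rceil,\qquad k=4\ell.$$
We say *few* for a quantity bounded by $2^{\ell^{O(1)}}$.

### A. Reduction to the symmetric case

To canonize a string, repeatedly take the first orbit on which it is not constant. Restrict the coset to that orbit, canonize there, and take the preimage. A *call* will mean one such transitive instance. It has a domain $W$ of size $s$, a string $x$, and a coset $\Lambda$ with left group $G$. Step 1 below assigns it an integer $\mu\le s$.

Each call takes few steps of its own and makes few further calls. The parameters $s',\mu',G'$ of a further call satisfy one of the following.

- **(R1)** $G'$ is a section of $G$, and $s'\le s/2$.
- **(R2)** $G'$ is a section of $G$, $s'\le s$, and $\mu'\le0.9\mu$, where $\mu>0$.
- **(R3)** $\mathrm{alt}(G')\le\mathrm{alt}(G)/2$, and $s'\le\mathrm{alt}(G)^4$.

It follows that every call has $s\le n$ and that the recursion has depth $O(\ell^3)$. This gives the bound in Theorem V.1.

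We describe a call, assuming the following proposition. It is proved in the next two subsections.

**Proposition V.2.** *Let $\Lambda$ be a labeling coset of $W\sqcup C$, where $|W|=s\le n$ and $\ell^4/2\le|C|\le n$. Suppose that $G$ stabilizes both sets and is faithful on $W$. Suppose also that its kernel $N$ on $C$ has orbits of size at most $s/2$ on $W$. Given a group $F\le G$ that preserves $x$ and is giant on $C$, a program can canonize $x$ in $\Lambda$ with few steps and few calls of type (R1).*

**Step 1: a giant action.** Enumerate the block systems of $\hat G$. There are few, since every block is the least block containing some set of at most $\ell+1$ points. Consider the primitive actions on at least two blocks.

If one of them is not of the last kind in (F2) with $m\ge\ell^4$, its group has few elements. Put $\mu=0$ and branch over its kernel. All resulting calls have type (R1), and we are done.

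Otherwise take the first of these actions with least $m$, and put $\mu=m$. Branch over the stabilizer of the first of its $r$ coordinates. We keep the names $\Lambda$ and $G$ within a branch. Extend $\Lambda$ to the underlying $m$-set $\Omega$ of that coordinate. Now $G$ is giant on $\Omega$, and $W$ is partitioned into blocks of equal size indexed by the $e$-subsets of $\Omega$.

Suppose that $\Delta$ is a labeling coset of $\Omega$ with the same codomain as $\Lambda|\Omega$. Split it into at most two cosets according to parity. Each of these lies in $\Lambda|\Omega$, if necessary after multiplication by the transposition of the first two labels. We call their preimages in $\Lambda$ the *pullbacks* of $\Delta$.

If the group of $\Delta$ has $\mathrm{alt}\le0.9m$, canonizing $x$ in a pullback makes only calls of types (R1) and (R2). Indeed, an orbit of size greater than $s/2$ meets at least two of our blocks. It therefore has a primitive block action with $\mathrm{alt}\le0.9m$.

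For $T\subseteq\Omega$ with $|T|\ge2$, let $\Lambda_T$ consist of the members of $\Lambda$ that give $T$ the least labels of $\Omega$. To construct it, split the corresponding labelings of $\Omega$ by parity, join the parts contained in $\Lambda|\Omega$, and take the preimage.

**Step 2: local certificates.** For every $k$-set $T\subseteq\Omega$, start from $\Lambda_T$ and repeat the following.

Let $L$ be the current left group. Stop if $L$ is not giant on $T$. Otherwise let $W_T$ be the set of affected points of $W$, and stop if $L$ preserves $x|W_T$. If it does not, canonize $x|W_T$ by branching over the pointwise stabilizer of $T$. By (F4), these calls have type (R1). Each repetition shrinks the coset, so there are at most $\log|G|$ repetitions.

Call $T$ *full* if the final group $L$ is giant on $T$. In that case let $F_T$ be the pointwise stabilizer of $W\setminus W_T$ in $L$. We construct it as a preimage of the identity. It preserves $x$, and it is giant on $T$ by (F4).

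If $T$ is not full, its final coset induces some but not all orderings of $T$. Let $Q\subseteq\Omega^k$ consist of these orderings, over all sets $T$ that are not full. Call two points *twins* if their transposition preserves $Q$. This is an equivalence relation.

**Step 3: no twin class has more than $0.9m$ points.** We use the argument of Babai's Design Lemma [2].

Compute the stable $(k+1)$-dimensional Weisfeiler–Leman coloring $\chi$ of $(\Omega,Q)$. For a tuple $\bar u$ of length at most $k-1$, the coloring
$$\chi_{\bar u}(v,w)=\chi(\bar u,v,w,\dots,w)$$
is a coherent configuration. We claim that for some $\bar u$, it has no vertex class of more than $0.9m$ points on which all pairs of distinct points have the same color.

Suppose instead that every $\bar u$ has such a class $C_{\bar u}$. Let $M$ be the incidence matrix of a color between $C_{\bar u}$ and another vertex class. By coherence, $MM^{\mathsf T}$ has constant diagonal and constant off-diagonal entries. It is singular because the other class is smaller. Hence the two constants agree, and all rows of $M$ are equal. Thus each point outside $C_{\bar u}$ sees all of $C_{\bar u}$ in one color.

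Since $\chi_{\bar uv}(w,w)=\chi_{\bar u}(v,w)$, we obtain $C_{\bar uv}=C_{\bar u}\setminus\{v\}$. By induction, $C_{\bar u}=C_\emptyset\setminus\bar u$. Consequently, replacing an entry from $C_\emptyset$ by an unused point of $C_\emptyset$ never changes membership in $Q$. On any tuple, a transposition within $C_\emptyset$ amounts to at most three such replacements. So $C_\emptyset$ lies in a twin class, a contradiction.

For each $\bar u$ as in the claim, we construct labeling cosets of $\Omega$ with $\mathrm{alt}\le0.9m$. If every vertex class has at most $0.9m$ points, take the color-preserving labelings. Otherwise the largest class carries a non-diagonal color of degree at most $m/2$. The first such color is a regular directed graph whose components are strongly connected and have equal size.

- If it has several components, take the labelings that map them onto consecutive intervals. Their group is a wreath product with $\mathrm{alt}\le m/2$.
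- If it is connected, apply Lemma IV.2 from every root. The calls made there have type (R3).

In both cases, allow all labelings of the fewer than $0.1m$ remaining points. Finally, branch over all pullbacks of all the cosets constructed.

**Step 4: a twin class $C$ has more than $0.9m$ points.** Every $k$-set $T\subseteq C$ is full, since $Q$ contains all or none of its orderings. Let $F$ be generated by the groups $F_T$ for $T\subseteq C$.

The group $F$ preserves $\Lambda$ and $x$. By (E) it preserves $Q$, and hence $C$. Any two 6-tuples from $C$ lie in a common $k$-set, so $F$ is 6-transitive on $C$. By (F5) it is giant on $C$.

Pass to $\Lambda_C|(W\sqcup C)$, whose left group contains $F$. An orbit of its kernel on $C$ lies in blocks whose indices have one fixed intersection with $C$. If that intersection is empty, these blocks cover at most $0.1s$ points. Otherwise the intersection is a non-empty proper subset of $C$, and they cover at most $s/|C|$ points. Proposition V.2 now completes the call.

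### B. Independent local problems

Let $\Lambda$ be a labeling coset whose domain contains disjoint $G$-invariant sets $Y$ and $C$. Let $F\le G$ be giant on $C$, and let $N$ be the kernel of $G$ on $C$.

**Definition V.3.** A *support map* is a $G$-equivariant map $S$ from $Y$ to the subsets of $C$ of size at most $k$, such that
$$(F_w)^C\ge\mathrm{Alt}(C\setminus S(w))\quad\text{for all }w\in Y.$$

The map must be equivariant under the whole of $G$, while the stabilizer condition concerns $F$. The next proof needs both requirements.

**Lemma V.4.** *Suppose that $|Y|+|C|\le n^3$ and $|C|\ge\ell^4/2$. Given a support map and an $F$-invariant string $y$ on $Y$, a program can canonize $y$ in $\Lambda$ with few steps and few calls. Each call is on a subset of an $N$-orbit in $Y$, under a section of $G$.*

*Proof.* Branch over the subgroup of $\hat G$ that is even on the labels of $C$ and fixes the first $k(k+1)$ of them. Consider one branch $\Lambda_*$, with left group $G_*$. The points carrying the fixed labels form disjoint ordered sets $B_0,\dots,B_k$, each of size $k$. Let $U$ be the rest of $C$. The group $F_*=F\cap G_*$ induces $\mathrm{Alt}(U)$, and $G_*=F_*N$.

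We will canonize $y$ on the points whose support lies in $U$. This suffices. Afterwards we repeat the construction on the remaining points, replacing $C$ by $U$, $F$ by $F_*$, and $S(w)$ by $S(w)\cap U$. Every remaining support loses a point in each round. So $k+1$ rounds finish the work, and together they fix only $O(\ell^3)$ points of $C$.

We use one observation to bound the calls. If $g\in G_*$ fixes $S(w)$ pointwise, some element of $F_w$ acts on $C$ as $g$ does. Hence
$$w^g\in w^N.\tag{1}$$

For $0\le j\le k$, define
$$Y_j=\{w\in Y:\ S(w)\subseteq U\cup B_{j+1}\cup\dots\cup B_k,\quad |S(w)\cap U|\le j\}.$$
As $j$ increases, we allow one more support point in $U$ and give up the spare set $B_j$. Our target is $Y_k$.

For a $j$-set $V\subseteq U$ with $j\ge1$, put
$$Y_V=\{w\in Y_j:S(w)\cap U=V\},$$
$$R_V=\{g\in N: g\text{ fixes }Y_j\setminus Y_V\text{ pointwise}\}.$$
The group $N$ preserves supports, so it stabilizes $Y_V$ and normalizes $R_V$. The sets $Y_V$ are disjoint from $Y_{j-1}$, and they partition $Y_j\setminus Y_{j-1}$.

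**Claim.** *If $g\in N$ preserves $y|Y_{j-1}$, then $g=uh$, where $h\in R_V$ and $u\in N$ preserves $y|Y_V$. If $g$ fixes $Y_{j-1}$ pointwise, then $u$ can be taken to fix $Y_V$ pointwise.*

The choices in the proof of this claim belong to the analysis. The program does not make them.

Write $V=\{v_1,\dots,v_j\}$. Take distinct $t_1,\dots,t_j\in B_j$ and distinct $z,z'\in B_0$. Put $Z_i=B_0\cup\{v_i,t_i\}$, and let $P_i$ be the set of points of $Y$ whose support misses $Z_i$.

Apply (F4) to the subgroup of $F$ whose action on $C$ lies in $\mathrm{Alt}(Z_i)$, acting on $Y\sqcup C$. By Definition V.3, the points of $P_i$ are unaffected. So some $f_i\in F$ fixes $P_i$ pointwise and induces $(v_i\ t_i)(z\ z')$ on $C$. Define
$$g_0=g,\qquad g_i=g_{i-1}\,f_i^{-1}g_{i-1}^{-1}f_i.$$

All these elements lie in $N$. Each $P_i$ is invariant under $N$ and under $f_1,\dots,f_j$. Thus $g_i$ fixes $P_i$ pointwise, and so do $g_{i+1},\dots,g_j$. The support of a point of $Y_j\setminus Y_V$ misses $B_0$, $B_j$, and some $v_i$, so that point lies in some $P_i$. Hence $g_j\in R_V$.

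Expanding the definition gives $g_j=gq$. Here $q$ is a product of elements $f^{-1}g^{\pm1}f$, where each $f$ is a non-empty product of distinct $f_i$. The element $f^{-1}$ moves at least one point of $V$ into $B_j$, and so it maps $Y_V$ into $Y_{j-1}$. Since $F$ preserves $y$, every factor of $q$ preserves $y|Y_V$. If $g$ fixes $Y_{j-1}$ pointwise, every factor fixes $Y_V$ pointwise. Taking $u=q^{-1}$ and $h=qg_jq^{-1}$ proves the claim.

We now construct cosets $\Lambda_j\subseteq\Lambda_*$ on which $y|Y_j$ has constant image. They need not be nested. By (E), each of their left groups contains $F_*$. To obtain $\Lambda_0$, canonize $y|Y_0$ in $\Lambda_*$. By (1), the calls are of the permitted kind.

Suppose that $\Lambda_{j-1}$ has been constructed, with left group $H$. Then $H=F_*(H\cap N)$. Extend $\Lambda_{j-1}$ to the set $I$ of $j$-subsets of $U$. Put $D_0=Y_{j-1}\sqcup C\sqcup I$, and let $b_0$ be the least label of $I$.

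For $V\in I$, let $R_V^*$ act as $R_V$ on $Y_V$ and trivially on $D_0$. Define
$$\Psi_V=R_V^*\cdot\bigl(\Lambda_{j-1}[V\to b_0]\,|\,(D_0\sqcup Y_V)\bigr).$$
This is a coset, because the stabilizer $H_V$ normalizes $R_V$. The numerical image of $R_V^*$ can be computed from $\hat G$ and the image of $S$. So $\Psi_V$ can be constructed by multiplication on the right.

Canonize $y|Y_V$ in $\Psi_V$, first branching over the pointwise stabilizer of $V$. By (1), these calls are again of the permitted kind. Denote the result by $\Theta_V$.

The left group of $\Psi_V$ is $(F_*)_V(H\cap N)R_V^*$. By the claim, the orbit of $y|Y_V$ under this group is already its orbit under $R_V^*$. Therefore $R_V^*\Theta_V=\Psi_V$, and
$$\Theta_V|D_0=\Lambda_{j-1}[V\to b_0]|D_0.$$
Moreover, $F_*$ is transitive on $I$. By equivariance, all $\Theta_V$ have the same right group and give the same image of the string. Lemma III.3 glues them into a coset $\Theta$ on which $y|Y_j$ has constant image.

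It remains to check that these labelings are allowed by $\Lambda_*$. Take $\theta\in\Theta$, and take $\lambda\in\Lambda_{j-1}$ agreeing with it on $D_0$. On $D_0\sqcup Y_V$ they differ by an element of $H_VR_V^*$ that is trivial on $D_0$. Its factor in $H_V$ lies in $N$ and fixes $Y_{j-1}$ pointwise. By the second part of the claim, there is an $r_V\in R_V$ with $\theta=r_V\lambda$ on $Y_V$.

Each $r_V$ fixes $C$ and the rest of $Y_j$. So $\theta$ agrees on $Y_j\sqcup C$ with $\bigl(\prod_Vr_V\bigr)\lambda\in\Lambda_*$. We can therefore define $\Lambda_j$ as the preimage of $\Theta|(Y_j\sqcup C)$ in $\Lambda_*$.

All index sets and all sets of branches have few elements, which gives the cost bound. ∎

### C. Aligning supports

We return to the setting of Proposition V.2. A support map on $W$ need not exist. For example, take $G=\mathrm{Sym}(C)\times\mathrm{Sym}(C')$ and $W=C\times C'$, and let $F$ be the stabilizer of a perfect matching. Under $G$, a pair depends on one point of $C$. Under $F$, it usually depends on two. We show that such a discrepancy always lets us shrink $G$.

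Let $w$ be a point of a $G$-set of size at most $3n$, and let $L\in\{F,G\}$. Applying (F3) to $(L_w)^C$ gives a set $S_L(w)$ of at most $k$ points. It is the complement of the largest orbit of $L_w$ on $C$. A program can compute it, since Lemma III.2(d) extends $F$ to any $G$-set that has been constructed.

We always have $S_G(w)\subseteq S_F(w)$. Call the $G$-set *aligned* if equality holds for all $w$. In that case $S_G$ is a support map. If $S_F$ is $G$-equivariant, then $G_w$ stabilizes $S_F(w)$, and so the set is aligned.

Fix a chief series $1=M_0<M_1<\dots<G$ passing through $N$. Call a factor below $N$ *large* if it is a power of $\mathrm{Alt}(d)$ with $d\ge|C|/2$. Each of its simple factors has $d$ *ideal points*, namely the point stabilizers of its natural action. The group $G$ permutes the ideal points of a large factor transitively by conjugation.

There are at most $3s$ ideal points altogether. Indeed, $2^{\lfloor d/2\rfloor-1}$ divides $|\mathrm{Alt}(d)|$, while $|G|$ divides $s!$, whose 2-part is less than $2^s$.

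**Lemma V.5.** *Let $M_i\le N$ act trivially on a $G$-set $Y$ of size at most $n$. If the ideal points of every large factor above $M_i$ are aligned, then $Y$ is aligned.*

*Proof.* Take $w\in Y$, and put $S=S_G(w)$ and $Z=C\setminus S$. Let $P$ be the preimage of $\mathrm{Alt}(Z)$ in $G$, and let $L$ be the kernel of $P$ on the orbit $w^P$. This orbit is unaffected, so $L^C=\mathrm{Alt}(Z)$ by (F4). Thus $P=NL$, and $M_i\le L$.

Let $\Xi_0$ consist of the ideal points $\xi$ of large factors above $M_i$ that satisfy $S_G(\xi)\subseteq S$. Let $K$ be the pointwise stabilizer of $\Xi_0$ in $F\cap P$. By alignment, the points of $\Xi_0$ are unaffected for $F\cap P$. So $K^C=\mathrm{Alt}(Z)$ by (F4).

The groups $M_qL/L$, for $M_i\le M_q\le N$, form a normal series of $P/L$. Each factor $M_qL/M_{q-1}L$ is a quotient of $M_q/M_{q-1}$, and $L$ centralizes it.

Suppose that $M_q/M_{q-1}$ is large. Then this quotient is $P$-isomorphic to the product of some of its simple factors. Their ideal points are fixed by $L$, so they belong to $\Xi_0$ and are fixed by $K$. Hence $K$ centralizes the quotient. The quotient has trivial center, so the corresponding factor in the induced series of $KL/L$ is trivial.

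It follows that every composition factor of $KL/L$ is a section of a composition factor of $N$ that does not belong to a large factor. Such a factor is either $\mathrm{Alt}(d)$ with $d<|C|/2$, or a non-alternating simple group that embeds in $\mathrm{Sym}(s)$. In the second case (F2) bounds its order by $n^{1+\ell}$. In both cases it is smaller than $\mathrm{Alt}(Z)$.

Thus $\mathrm{Alt}(Z)$ is not a quotient of $K/(K\cap L)$. Since $\mathrm{Alt}(Z)$ is simple, $K\cap L$ maps onto it. But $K\cap L\le F_w$, so $S_F(w)=S$. ∎

**Lemma V.6.** *If $W$ is not aligned, a program can construct a proper subcoset of $\Lambda$ whose left group contains $F$. This takes few steps and few calls of type (R1).*

*Proof.* The construction uses only $\Lambda$, $C$ and $F$, so by (E) the left group of the result contains $F$.

By Lemma V.5, the ideal points of some large factor are not aligned. Take the highest such factor $M_i/M_{i-1}$. Let $J$ be its set of simple factors, and let $\Xi=\bigsqcup_{j\in J}\Xi_j$ be its set of ideal points. The group $M_i$ acts trivially on $J$, so Lemma V.5 shows that $J$ is aligned. Write $S$ for its support map. From $|\Xi|\le3s$ we get $2|J|\le s/2$.

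The relation
$$\sigma=\{(\xi,v):\ \xi\in\Xi,\ v\in S_F(\xi)\}$$
is invariant under $F$ but not under $G$. Let $\sigma_j$ be its restriction to $\Xi_j\times C$, and let $b_0$ be the least label of $J$.

*One simple factor.* For each $j$, we first canonize $\sigma_j$ in $\Lambda[j\to b_0]$. Branch over the subgroup that fixes $S(j)$ pointwise and is even on both $C$ and $\Xi_j$. This subgroup contains $M_i$. So in a branch $\Lambda'$, the group induced on $C\sqcup\Xi_j$ is
$$\mathrm{Alt}(C\setminus S(j))\times\mathrm{Alt}(\Xi_j).$$

The multiset of the sets $S_F(\xi)$, for $\xi\in\Xi_j$, is invariant under $F_j$ and hence under $\mathrm{Alt}(C\setminus S(j))$. Compute its numerical image, and assign these sets in increasing order to the labels of $\Xi_j$. Lifting $\Lambda'|C$ along $\sigma_j$ then gives a coset on $C\sqcup\Xi_j$ under which $\sigma_j$ has constant image.

Split this coset by parity on $\Xi_j$. Each part lies in $\Lambda'|(C\sqcup\Xi_j)$, if necessary after transposing the first two labels of $\Xi_j$. Take the preimages, and join those with least image over all parts and branches. We obtain a coset $\Theta_j\subseteq\Lambda[j\to b_0]$. By (E), its left group is the full stabilizer $H_j$ of $\sigma_j$ in $G_j$.

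Suppose that the resulting images are not all equal. Their ranks form a string on $J$ that is invariant under $F$ but not under $G$. Canonizing it by Lemma V.4 gives the required subcoset. So assume that the images are equal. Then all $\Theta_j$ have the same right group $\hat H$.

*Comparing the factors.* Consider the transitive $G$-set
$$Y=\Lambda/(\hat H\hat M_i),$$
with the marked points $y_j=\Theta_j\hat M_i$. The stabilizer of $y_j$ is $H_jM_i$, and there is an equivariant map $Y\to J$ sending $y_j$ to $j$. The set of marked points is $F$-invariant.

An element of $N_j$ that is even on $\Xi_j$ agrees on $C\sqcup\Xi_j$ with an element of $M_i$, so it lies in $H_jM_i$. Hence $|y_j^{N_j}|\le2$, and the $N$-orbits on $Y$ have size at most $2|J|\le s/2$. Also $F_j$ fixes $y_j$ and $|G:F_jN|\le2|J|$. Therefore $|Y|\le4|J|^2\le n^2$.

We check that assigning $S(j)$ to every point over $j$ is a support map on $Y$. Let $P$ be the preimage of $\mathrm{Alt}(C\setminus S(j))$ in $G_j$. Since $J$ is aligned, $P=(F\cap P)N_j$, so $|y_j^P|\le2$. The group $P$ is normal in $G_j$, which is transitive on the fiber over $j$. So all $P$-orbits in that fiber have size at most 2. The stabilizer in $F\cap P$ of any point of the fiber therefore has index at most 2, and it still induces $\mathrm{Alt}(C\setminus S(j))$.

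If $|Y|>|J|$, the marked set is not $G$-invariant. Canonizing it by Lemma V.4 gives the required subcoset.

Otherwise $H_jM_i=G_j$. Let $O$ be the $G$-set of orientations of the sets $\Xi_j$, where an orientation is an ordering up to even permutations. It has $2|J|$ points, and Lemma III.2(c) constructs it. The group $M_i$ acts trivially on $D_0=C\sqcup J\sqcup O$, so
$$\Theta_j|D_0=\Lambda[j\to b_0]|D_0.$$
Lemma III.3 glues the cosets $\Theta_j|(D_0\sqcup\Xi_j)$ into a coset $\Theta$ under which $\sigma$ has constant image.

Every $\theta\in\Theta$ agrees on $D_0$ with some $\lambda\in\Lambda$. Since they agree on $O$, they differ by an even permutation on each $\Xi_j$, and hence by an element of $M_i$. Thus $\Theta\subseteq\Lambda|(D_0\sqcup\Xi)$. Its preimage in $\Lambda$ is proper, because $\sigma$ is not $G$-invariant. ∎

*Proof of Proposition V.2.* Apply Lemma V.6 until $W$ is aligned. Each application at least halves $|G|$, and it preserves the hypotheses of the proposition. So there are at most $n^2$ applications. Then $S_G$ is a support map on $W$, and Lemma V.4 canonizes $x$. Its calls lie within $N$-orbits and therefore have type (R1). ∎

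This completes the proofs of Theorems V.1 and 1.

**Corollary V.7.** *There is an $\varepsilon>0$ such that CPT+grp captures P on the structures in which at most $2^{(\log|A|)^\varepsilon}$ elements occur in relations.*

*Proof.* Canonize the substructure on those elements and count the others. For small enough $\varepsilon$, the bound of Theorem V.1 is polynomial in $|A|$. ∎

## VI. Conclusion

When cosets are values, elementary operations on permutation groups suffice for canonization without choice. The cost is polynomial on classes that exclude a topological subgraph, and quasi-polynomial on all structures. In particular, a separation of CPT+grp from P cannot rest on a lower bound of the form $2^{n^{\Omega(1)}}$ for its programs.

Whether CPT+grp captures P remains open. A positive answer by way of canonization would put graph isomorphism in P. Two more accessible questions are whether the choiceless cost can be reduced to $n^{O(\log n)}$, matching [19], and whether Theorem 2 holds in a fixed-point logic whose coset variables have bounded arity.
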